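\documentclass[11pt, notitlepage]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,slashed}
\usepackage{hyperref}

\newtheorem{Def}{Definition}[section]
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Th}[Def]{Theorem}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Rq}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\jb}[1]{\langle #1 \rangle}

\title{Asymptotic properties of the Vlasov-Maxwell system\\ at the critical decay rate in dimensions $n\geq 3$}
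\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global existence and decay for the massive Vlasov-Maxwell system in every dimension $n\geq3$, for small distribution functions and an electromagnetic field of arbitrary size. The data only have to decay at the rates $|x|^{-1}$ for the field and $|x|^{-2}|v|^{-n}$ for the distribution functions, up to factors satisfying a Dini condition, so that the charge and the energy may be infinite. For data which decay faster we obtain the linear decay rates. In dimension $4$, this removes the neutrality assumption and the logarithmic loss of the known result. The main ingredient is a family of commutators, modified in the velocity directions by solving a Riccati equation.

We also prove that the Dini condition cannot be weakened and that, for $n\geq5$, the smallness of the distribution functions cannot be removed. In these dimensions, there are smooth compactly supported plasmas held in equilibrium by their own magnetic field.
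\end{abstract}

\tableofcontents

\section{Introduction}

We consider $K\geq1$ species of massive particles in dimension $n\geq3$, governed by the Vlasov-Maxwell system
\begin{align}
v^0_k\,\partial_tf_k+v^i\partial_if_k+e_k\,v^\mu {F_\mu}^j\partial_{v^j}f_k&=0,\label{V}\\
\nabla^\mu F_{\mu\nu}=\sum_{k=1}^Ke_kJ(f_k)_\nu,\qquad dF&=0,\label{M}
\end{align}
with data $f_k(0,\cdot,\cdot)=f_{0k}$ and $F(0,\cdot)=F_0$ satisfying the constraint equations. Here,
\begin{itemize}
\item $m_k>0$ and $e_k\in\R$ are the mass and the charge of the species $k$, and $v^0_k=\sqrt{m_k^2+|v|^2}$;
\item $f_k(t,x,v)$, defined on $\R_+\times\R^n\times\R^n$, has current $J(f_k)^\nu=\int f_k\,v^\nu\,dv/v^0_k$;
\item $F(t,x)$ is a $2$-form, and $E^i=F_{0i}$ is the electric field.
\end{itemize}
The system is invariant under $(f,F)\mapsto(\lambda^2f(\lambda t,\lambda x,v),\lambda F(\lambda t,\lambda x))$. The critical decay rates are therefore $|x|^{-1}$ for $F_0$ and $|x|^{-2}$ for $f_0$, in all dimensions. In velocity, $|v|^{-n}$ is the threshold for the current to be defined. Our purpose is to reach these three thresholds at once.

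\subsection{Global in time solutions}

In dimension $3$, Glassey and Strauss \cite{GS1} proved that a classical solution persists as long as its velocity support is bounded. A recent preprint \cite{OAI} announces global regularity for one species, large compactly supported $f_0$ and fields of finite energy. These results concern finite time intervals and are not used here.

\subsection{Previous work on small data solutions}

The first decay estimates in dimension $3$ are due to Glassey-Strauss \cite{GS2}, for small compactly supported data, and to Schaeffer \cite{Sc}, who allowed unbounded velocities. Bigorgne \cite{B3} and Wang \cite{Wang} removed all support conditions. In \cite{B3} the decay in $v$ is optimal, but the field is small and $f_0$ decays very fast in $x$. Wei and Yang \cite{WY} allowed large fields, assuming $F_0=O(|x|^{-2})$ and $f_0\leq\epsilon(1+|x|+|v|)^{-q}$ with $q>9$. Decay of higher derivatives and modified scattering for large fields were obtained in \cite{Bscat}. We refer to \cite{PB,MPB} for finer asymptotics and to \cite{Bwave} for a recent account of the subject.

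For $n\geq4$, the best result we know is that of Bigorgne \cite[Theorems 1.1 and 6.1]{B4}, which is the starting point of this paper. It requires a small field, with $N\geq\frac52n+1$ derivatives for $F_0$ and $N+n$ for $f_0$. Its norms correspond to the decay
$$F_0=O(|x|^{-\frac{n+2}2-\delta}),\qquad f_0=O(|x|^{-n-1-\delta}|v|^{-n-2-\delta}),\qquad\delta>0.$$
When $n=4$, the plasma has to be neutral and the estimates on the field contain a logarithmic loss.

\subsection{Results}

We write $\jb x=\sqrt{1+|x|^2}$, $\tau_+=\sqrt{1+t^2+|x|^2}$, $\tau_-=\jb{t-|x|}$ and $n_*=\lfloor n/2\rfloor+1$. The derivatives $\LL_{Z^\gamma}$ and $\widehat Z^\gamma$ along the Poincar\'e and scaling vector fields, and the null components $\alpha,\underline\alpha,\rho,\sigma$, are recalled in Section \ref{sec2}. We set $|G|_g^2=|\alpha(G)|^2+|\rho(G)|^2+|\sigma(G)|^2$.

\begin{Def}
A smooth function $\varphi:[1,\infty[\,\to\,]0,\infty[$ is admissible if
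$$|r\varphi'(r)|\leq\tfrac14\varphi(r)\qquad\text{and}\qquad\int_1^\infty\varphi(r)\frac{dr}r<\infty.$$
We then set $\psi(v)=\varphi(\jb v)\jb v^{-n}\in L^1(\R^n)$. An initial data set is regular if it is smooth and if every $\jb v^{|\gamma|}\partial_x^\beta\partial_v^\gamma f_{0k}$ is $O(\psi(v))$, locally uniformly in $x$.
\end{Def}

Examples are $r^{-\delta}$ with $0<\delta\leq\frac14$, and $\log^{-1-\delta}(C+r)$ with $C$ large. Only the integral condition matters. Indeed, a bounded nonincreasing function satisfying it is dominated by a multiple of its multiplicative convolution with $(r^{1/4}+r^{-1/4})^{-1}$, which is admissible.

\begin{Th}\label{Th1}
Let $n\geq3$, $N\geq2n_*$, $\Lambda>0$ and let $\varphi$ be admissible. There exists $\epsilon_0>0$ such that, if $\epsilon\leq\epsilon_0$, every regular initial data set satisfying
\begin{align}
\sum_{|\beta|\leq N}\jb x^{|\beta|}|\partial_x^\beta F_0|&\leq\Lambda\,\frac{\varphi(\jb x)}{\jb x},\label{H1}\\
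\sum_k\sum_{|\beta|+|\gamma|\leq N}\jb x^{|\beta|}\jb v^{|\gamma|}|\partial_x^\beta\partial_v^\gamma f_{0k}|&\leq\epsilon\,\frac{\varphi(\jb x)}{\jb x^2}\,\frac{\varphi(\jb v)}{\jb v^n}\label{H2}
\end{align}
gives rise to a unique global smooth solution. It satisfies the following estimates, with constants depending only on $n$, $N$, $\Lambda$, $\varphi$, the masses and the charges.
\begin{itemize}
\item Energy bounds: for $|\gamma|\leq N$, $R\geq1$ and $0\leq t\leq R$,
$$\int_{|x|\leq R-t}|\LL_{Z^\gamma}F|^2(t,x)\,dx\lesssim R^{n-2}\varphi(R)^2.$$
\item Pointwise decay of the field: for $|\gamma|\leq N-n_*$,
$$|\LL_{Z^\gamma}F|\lesssim\frac{\varphi(\tau_+)}{\sqrt{\tau_+\tau_-}},\qquad|\LL_{Z^\gamma}F|_g\lesssim\frac{\varphi(\tau_+)}{\tau_+}.$$
\item Pointwise decay of the velocity averages: for $|\gamma|\leq N-n_*-1$,
$$\int|f_k|\,dv+|\LL_{Z^\gamma}J(f_k)|\lesssim\epsilon\,\frac{\varphi(\tau_+)}{\tau_+\tau_-}.$$
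\item Along every characteristic, $\jb{v(t)}\sim\jb{v(0)}$ and $v(t)$ has a limit as $t\to\infty$.
\end{itemize}
\end{Th}

Additional decay of the data is propagated, with no additional smallness. Given $\sa>1$, let
$$\RR_\nu=\tau_+^{-\nu}\int_{\tau_-}^{2\tau_+}\lambda^{\nu-\sa-1}d\lambda\ \sim\
\begin{cases}\tau_+^{-\sa}&\text{if }\sa<\nu,\\ \tau_+^{-\nu}\log(2\tau_+/\tau_-)&\text{if }\sa=\nu,\\ \tau_+^{-\nu}\tau_-^{\nu-\sa}&\text{if }\sa>\nu.\end{cases}$$

\begin{Th}\label{Th2}
Consider a solution given by Theorem \ref{Th1}. Suppose that the left hand side of \eqref{H2} is $O(\jb x^{-\sbb}\jb v^{-\scc})$, with $\sbb>2$, $\sbb\neq n$ and $\scc>n+2$, and let $\bar\sbb=\min(\sbb,n)$.
\begin{enumerate}
\item For $|\gamma|\leq N-n_*-1$, we have $\int|f_k|\,dv+|\LL_{Z^\gamma}J(f_k)|\lesssim\tau_+^{-\bar\sbb}$.
\item Suppose also that $N\geq2n_*+3$ and that the left hand side of \eqref{H1} is $O(\jb x^{-\sa})$, with $1<\sa\leq\bar\sbb-1$. Then, for $|\gamma|\leq N-2n_*-3$,
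$$|\LL_{Z^\gamma}F|\lesssim\RR_{\frac{n-1}2},\qquad|\LL_{Z^\gamma}F|_g\lesssim\RR_{\frac{n+1}2}.$$
\item If moreover $\sa>2$, which requires $n\geq4$, then $\int|\widehat Z^\gamma f_k|\,dv\lesssim\tau_+^{-\bar\sbb}$ for the same $\gamma$, and $f_k(t,x+tv/v^0_k,v)$ has a limit as $t\to\infty$ for every $(x,v)$.
\end{enumerate}
\end{Th}

\begin{Rq}
For $n\geq4$, the choice $\sbb>n$, $\sa=\frac{n+2}2$ gives the rates of \cite{B4} for $\int|\widehat Z^\gamma f_k|dv$, $\underline\alpha$, $\rho$ and $\sigma$, now with no logarithm, for large fields and for any total charge. One can go up to the Coulomb rate $\sa=n-1$. In dimension $4$, global existence requires $6$ derivatives of the data, instead of $11$ for $F_0$ and $15$ for $f_0$.

Theorem \ref{Th1} is also new for $n=3$. There, the rate $\tau_+^{-3}$ holds as soon as $f_0$ decays faster than $|x|^{-3}|v|^{-5}$, even if $F_0$ only satisfies \eqref{H1}.
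\end{Rq}

\begin{Rq}\label{Rqalpha}
The arXiv version of \cite[Theorem 6.1]{B4} also states the rate $\tau_+^{-(n+2)/2}$ for $\alpha$, up to a logarithm. We do not recover it, and it cannot hold for $n\geq4$. Take $f=0$ and $F=d\big(g(t,r)(x^1dx^2-x^2dx^1)\big)$, where $g$ is a nonzero radial solution of the wave equation in $\R^{1+(n+2)}$ with small smooth compactly supported data. Along an outgoing cone, $g=r^{-(n+1)/2}g_\infty(t-r)+O(r^{-(n+3)/2})$, and this expansion can be differentiated. Up to an angular factor, $\alpha$ equals $r^{-1}(\partial_t+\partial_r)(r^2g)$, whose leading term is $\frac{3-n}2r^{-(n+1)/2}g_\infty$. See \cite{Ort} for the peeling of Maxwell fields in high dimensions.
\end{Rq}

\subsection{Optimality of the hypotheses}

The Dini condition in $v$ is the integrability of $\psi$. The next result, proved in a more precise form in Section \ref{sec7}, concerns the Dini condition in $x$ and the smallness of $f_0$.

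\begin{Th}\label{Th3}
\begin{enumerate}
\item Let $n\geq3$ and let $\varphi>0$ be bounded, with $|r\varphi'|\leq\varphi/4$ and $|(r\partial_r)^j\varphi|\lesssim_j\varphi$ for all $j$. If $\int_1^\infty\varphi(r)\,dr/r=\infty$, there are smooth data, compactly supported in $v$ and satisfying \eqref{H1}--\eqref{H2} with arbitrarily small $\Lambda$ and $\epsilon$, which have no global solution with bounded momenta on each characteristic.
\item Let $n\geq5$. The system with two species of unit mass and charges $\pm1$ has a smooth stationary solution with $0\leq f_\pm\in C_c^\infty(\R^{2n})$, $f_\pm\neq0$ and $|\partial_x^\beta F|\lesssim_\beta\jb x^{-n-|\beta|}$.
\end{enumerate}
\end{Th}

The confined plasmas constructed for instance in \cite{BGS,Weber} rely on an external field. No such field is present in Theorem \ref{Th3}.

\begin{Rq}
Let us state what is not proved here. Our norms carry separate weights in $x$ and $v$, so they are not literally controlled by the $L^1$ norms of $\widehat Z^\beta f_0$ used in \cite{B4}. We need smallness of $N$ derivatives of $f_0$, whereas \cite{WY} only needs smallness of $f_0$. We do not treat massless particles or the dimension $2$, and we do not know whether large distribution functions disperse when $n=3$ or $4$.
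\end{Rq}

\subsection{The main difficulties and ingredients of the proof}

We use the vector field method of Klainerman \cite{Kl}, adapted to Maxwell fields in \cite{CK} and to Vlasov fields in \cite{FJS}. As in \cite{B4}, we exploit the null structure of the system and the flux of particles through outgoing cones.

\subsubsection{The slow decay of the force}

Under \eqref{H1}, a particle drifts by about $t\varphi(t)$ from free motion, so each commutation by $\widehat Z$ costs almost a full power of $t$. Modified vector fields were introduced in \cite{Sm,FJS2,B3} to remove logarithmic losses, by adding multiples of spacetime translations. We add multiples of $v$-derivatives instead, with coefficients solving a Riccati equation. The new fields still act as $Z$ on $F$, and their span is invariant under the nonlinear flow. The modification is only switched on at late times, where the remaining total force is small. This is how we handle large fields.

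\subsubsection{High velocities}

No power of $v^0$ can be lost. We work in the rest frame of each particle and prove an algebraic identity, Proposition \ref{key}, which is uniform in $v$. It requires one commutator which is not a symmetry of the Maxwell equations, the field $\Gamma_*$ of Section \ref{sec4}.

\subsubsection{Velocity averages and the top order}

Commuting a velocity average with a modified field produces its divergence, which costs a derivative. We avoid this loss by using one unmodified field in each commutation. The $L^2$ norms of $F$ then enter only through integrals along characteristics, and the multiplier $\partial_t$ is enough to close the estimates. Decay of velocity averages follows from a Harnack inequality, which needs only one commutation.

\subsection{Structure of the paper}

Section \ref{sec2} contains the notations and Section \ref{sec3} the estimates for the Maxwell equations. The modified vector fields are constructed in Section \ref{sec4}. Theorems \ref{Th1}, \ref{Th2} and \ref{Th3} are proved in Sections \ref{sec5}, \ref{sec6} and \ref{sec7}.

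\section{Notations and preliminaries}\label{sec2}

\subsection{Basic notations}

Let $\eta=\mathrm{diag}(-1,1,\dots,1)$, which we use to identify vectors and $1$-forms. We write $X=(t,x)$, $r=|x|$, $\omega=x/r$, $u=t-r$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. At $r=0$, $\omega$ is any unit vector. The slices $\Sigma_t$ and the cones $C_u=\{t-r=u\}$ carry the measure $dx$. With $B,C$ referring to an orthonormal frame of the spheres, the null components of a $2$-form $G$ are
$$\alpha_B=G_{BL},\qquad\underline\alpha_B=G_{B\underline L},\qquad\rho=\tfrac12G_{L\underline L},\qquad\sigma_{BC}=G_{BC}.$$
Norms $|\cdot|$ are Euclidean norms of Cartesian components. Repeated indices are summed.

After rescaling $v$ by $m_k$, the species $k$ has unit mass and moves in the field $(e_k/m_k)F$. All our estimates on Vlasov fields treat one species at a time in a given field. We therefore write the proofs for one species with unit mass and charge. We set
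$$v^0=\jb v,\qquad\vv=(v^0,v),\qquad\widehat v=\frac v{v^0},\qquad\theta^2=1-\widehat v\cdot\omega\geq\frac1{2(v^0)^2}.$$
For a vector $\xi$, let $H_\xi=\xi^\mu\partial_\mu$. If $\eta(\xi,\vv)=0$, let $V_\xi=\xi^j\partial_{v^j}$, so that $V_\xi\vv=\xi$.

\subsection{Vector fields}

Let $\mathbb K$ consist of the $\partial_\mu$, $\Omega_{ij}=x^i\partial_j-x^j\partial_i$, $\Omega_{0i}=t\partial_i+x^i\partial_t$ and $S=t\partial_t+r\partial_r$. For $Z\in\mathbb K$, let $A_Z$ be the $\eta$-antisymmetric part of its Jacobian matrix. Let $\iota_Z=1$ if $Z=S$ and $\iota_Z=0$ otherwise. We define
$$\widehat Z=Z+V_{A_Z\vv},\qquad\LL_Z=Z-A_Z,$$
where $Z$ acts on the Cartesian components of a tensor and $A_Z$ acts as a derivation. Thus $\LL_Z$ is the Lie derivative, up to a multiple of the identity when $Z=S$. We abbreviate $F^\gamma=\LL_{Z^\gamma}F$.

The following facts are classical (see \cite[Section 2]{B4} and \cite[Chapter II]{Sogge}):
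\begin{gather}
[H_\vv,\widehat Z]=\iota_ZH_\vv,\qquad\LL_ZJ(g)=J(\widehat Zg),\label{lift}\\
(t+r)L=S+\omega^i\Omega_{0i},\qquad\tau_-^{|\beta|}|\partial_{t,x}^\beta\phi|\lesssim\sum_{|\gamma|\leq|\beta|}|Z^\gamma\phi|.\label{gain}
\end{gather}
Moreover, if $(f,F)$ solves the system, then $dF^\gamma=0$ and the current $J_\gamma=\nabla^\mu F^\gamma_{\mu\,\cdot}$ is a linear combination of the $\LL_{Z^{\gamma'}}J(f)$ with $|\gamma'|\leq|\gamma|$.

\subsection{The rest frame of a particle}

With $\pi^a=v^a/(1+v^0)$, the vectors
$$\e_0=\vv,\qquad\e_a=\partial_a+\pi^a(\vv+\partial_t),\quad1\leq a\leq n,$$
form an $\eta$-orthonormal frame, and $|\e_\mu|\lesssim v^0$. We write $H_\mu=H_{\e_\mu}$ and $V_a=V_{\e_a}$. The Vlasov equation reads
$$T_Ff=0,\qquad T_F=H_0+F(\e_0,\e_a)V_a.$$
The field $T_F$ is divergence free for the measure $dX\,dv/v^0$.

Let $\mathbb D$ be the set of the $\widehat Z$ and the $V_a$, and put $A_{\widehat Z}=A_Z$, $A_{V_a}=0$. A direct computation gives
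\begin{gather*}
V_b\e_0=\e_b,\qquad V_b\e_a=\delta_{ab}(\e_0-\pi^c\e_c)+\pi^a\e_b,\\
(\widehat Z-A_Z)\e_0=0,\qquad(\widehat\Omega_{0i}-A_{\Omega_{0i}})\e_a=\delta_{ai}\pi^c\e_c-\pi^a\e_i.
\end{gather*}
For the other $Z$, $(\widehat Z-A_Z)\e_a$ is a constant combination of $\e_1,\dots,\e_n$. Hence, for all $D\in\mathbb D$,
\begin{equation}\label{frame}
(D-A_D)\e_\mu\ \text{is a combination of the }\e_\nu\text{ with coefficients affine in }\pi.
\end{equation}
In particular, $[D,V_a]$ is a combination of the $V_b$ with such coefficients.

The next lemma contains all the null structure that we need.

\begin{Lem}\label{null}
For any $2$-form $G$ and $0\leq\mu,\nu\leq n$, we have $|\eta(L,\e_\mu)|\leq v^0\theta^2$ and
$$|G(\e_\mu,\e_\nu)|\lesssim v^0\big(|G|_g+\theta^2|G|\big),\qquad|G(\partial_t,\e_\mu)|\lesssim v^0\big(|G|_g+\theta|G|\big).$$
\end{Lem}

\begin{proof}
The first bound holds because $L$ is null and $\eta(L,\e_0)=-v^0\theta^2$. Write $G=G'+L\wedge\xi$, where $\xi=\underline\alpha/2$ is tangent to the spheres and $|G'|\lesssim|G|_g$. The formula for $\e_a$ shows that $|\e_\mu\wedge\e_\nu|\lesssim v^0$, which handles $G'$.

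In $L\wedge\xi$ we may replace $\xi$ by $\xi'=\xi-\frac{\eta(\xi,\vv)}{\eta(L,\vv)}L$. This vector is orthogonal to $\e_0$ and $\eta(\xi',\xi')=|\xi|^2$, so $|\eta(\xi',\e_\mu)|\leq|\xi|$. The second bound follows. Finally, $|(L\wedge\xi)(\partial_t,\e_\mu)|=|\eta(\xi,\e_\mu)|$, and
$$\eta(\xi,\e_\mu)^2\leq|\xi|^2+\eta(\xi,\vv)^2\leq|\xi|^2\big((v^0)^2-(v\cdot\omega)^2\big)\leq2|\xi|^2(v^0)^2\theta^2.\qedhere$$
\end{proof}

\subsection{Weights and symbols}

We decompose $X=s\,\e_0+z_a\e_a$. Then $H_0s=1$, $H_0z_a=0$ and $t=sv^0+z\cdot v$. For $t\geq0$, let
$$W^2=(v^0)^2+|z|^2+\frac{ts}{v^0}.$$
Since $s=t/v^0-z\cdot\widehat v$, we have
\begin{equation}\label{W}
W\sim v^0+|z|+\frac t{v^0},\qquad|s|\lesssim W,\qquad\tau_+\lesssim v^0W.
\end{equation}

\begin{Def}
For a weight $m(t,x,v)>0$, $\OO(m)$ is the set of smooth functions $c(t,x,v)$, independent of the solution, such that $|D^\beta c|\lesssim_\beta m$ for every word $D^\beta$ in $\mathbb D$. We denote by $\OO^F_j(m)$ the set of finite sums of terms $c\,F^\gamma(\e_\mu,\e_\nu)$ with $c\in\OO(m)$ and $|\gamma|\leq j$.
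\end{Def}

\begin{Lem}\label{symb}
We have $\e_\mu^\nu\in\OO(v^0)$, $X^\mu\in\OO(\tau_+)$, $s,z_a\in\OO(W)$, and $m^\lambda\in\OO(m^\lambda)$ for $m\in\{v^0,\tau_+,W\}$ and $\lambda\in\R$. Moreover, $\widehat Zz_a\in\OO(1)z_b+\OO(v^0)$, and each $D\in\mathbb D$ maps $\OO_j^F(m)$ to $\OO_{j+1}^F(m)$.
\end{Lem}

\begin{proof}
Each $D\in\mathbb D$ is a combination of the $\tau_+\partial_\mu$ and $v^0\partial_{v^j}$ whose coefficients are classical symbols of order $0$ in $X$ or in $v$. This gives the statements on $\e_\mu$, $X$, $v^0$ and $\tau_+$. Next,
$$D\,\eta(X,\e_\mu)=\eta\big((D-A_D)X,\e_\mu\big)+\eta\big(X,(D-A_D)\e_\mu\big),$$
and $(D-A_D)X$ is $0$, $X$ or a constant vector. With \eqref{frame}, we get $s,z_a\in\OO(W)$. We also get the statement on $\widehat Zz_a$, because $(\widehat Z-A_Z)\e_a$ has no $\e_0$ component. Then $W^2\in\OO(W^2)$ by \eqref{W}. The last assertion follows from \eqref{frame} and the Leibniz rule.
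\end{proof}

\section{Energy estimate and technical results}\label{sec3}

Let $R^*\geq10$ and $0\leq t^*\leq R^*/10$. We work in
$$\DD=\{0\leq t\leq t^*,\ t+r\leq R^*\},\qquad\DD_R=\DD\cap\{t+r\leq R\}.$$
The set $\DD$ contains the causal past of each of its points. No constant will depend on $R^*$ or $t^*$. For $R\in\{1,2,4,\dots\}$, let $\Sh_R=\{R\leq1+t+r<2R\}$. Sums over $R$ are always dyadic. If $\varphi$ is admissible, then $\varphi(R')\sim\varphi(R)$ when $R'\sim R$, and
\begin{equation}\label{phi}
\sum_R\varphi(R)<\infty,\qquad\sum_{R'\leq R}(R')^\lambda\varphi(R')^j\lesssim R^\lambda\varphi(R)^j\quad(\lambda\geq1,\ j=1,2).
\end{equation}

\subsection{The energy estimate}

For a $2$-form $G$, let
$$\mathcal E[G](R)=\sup_t\int_{\Sigma_t\cap\DD_R}|G|^2dx+\sup_u\int_{C_u\cap\DD_R}|G|_g^2dx.$$
Suppose that $dG=0$ and $\nabla^\mu G_{\mu\nu}=J_\nu$. The energy identity with multiplier $\partial_t$, in the parts of $\DD_R$ lying below $\Sigma_t$ or below $C_u$, has nonnegative boundary terms. It gives
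\begin{equation}\label{energy}
\mathcal E[G](R)\lesssim\int_{|x|\leq R}|G|^2(0,x)\,dx+\int_{\DD_R}|G(\partial_t,J)|\,dxdt.
\end{equation}

\subsection{Sobolev and Harnack inequalities}

To a point $(t,x)$ we associate a set $Q\subset\Sigma_t$. It is the ball $\{|y|\leq1+t/2\}$ if $r\leq1+t/2$, and the shell $\{r-\tau_-/10\leq|y|\leq r\}$ otherwise. On $Q$ the weights $\tau_\pm$ are comparable to their values at $(t,x)$, and $|Q|\sim\tau_+^{n-1}\tau_-$.

We say that $(t,x)\in\Sh_R$ is in the \emph{wave zone} if $R\geq16$ and $|u|\leq R/10$. Outside the wave zone, $\tau_-\sim\tau_+$. In the wave zone we also use $Q'=C_u\cap\{R/4\leq t'\leq t\}$, on which $t'\sim|y|\sim R$, and we have $|Q'|\sim\tau_+^n$. If $(t,x)\in\DD$, then $Q$ and $Q'$ are contained in $\DD$.

\begin{Lem}\label{Sob}
We have
$$\sup_Q|\phi|^2\lesssim\frac1{|Q|}\sum_{|\gamma|\leq n_*}\int_Q|Z^\gamma\phi|^2.$$
If $\phi>0$ and $|Z\phi|\lesssim\phi$ for all $Z\in\mathbb K$, then $\sup_Q\phi\lesssim\inf_Q\phi$. Both statements hold on $Q'$, with $\mathbb K$ replaced by $\mathbb K'=\{\Omega_{ij},(t+r)L\}$.
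\end{Lem}

\begin{proof}
After rescaling, $Q$ is the unit ball or $[0,1]\times\mathbb S^{n-1}$, and $Q'$ is $[0,1]\times\mathbb S^{n-1}$. By \eqref{gain}, the derivatives in the rescaled variables are controlled by $\mathbb K$ on $Q$. On $Q'$ they are controlled by $\mathbb K'$. We apply the embedding $H^{n_*}\subset L^\infty$, or the mean value theorem to $\log\phi$.
\end{proof}

\begin{Lem}\label{tang}
For a $2$-form $G$, let $\mathcal T(G)=(i_LG,L\wedge G)$, so that $|\mathcal T(G)|\sim|G|_g$. For a vector field $G$, let $\mathcal T(G)=\eta(G,L)$. In both cases, for every word $(Z')^\beta$ in $\mathbb K'$,
$$|(Z')^\beta\mathcal T(G)|\lesssim\sum_{|\gamma|\leq|\beta|}|\mathcal T(\LL_{Z^\gamma}G)|.$$
\end{Lem}

\begin{proof}
The tensor $\mathcal T(G)$ is bilinear and Lorentz equivariant in $(G,L)$. As $\LL_{\Omega_{ij}}L=0$, we have $\Omega_{ij}\mathcal T(G)=\mathcal T(\LL_{\Omega_{ij}}G)+A_{\Omega_{ij}}\mathcal T(G)$. Let $A=\omega^iA_{\Omega_{0i}}$. Since $AL=L$ and $L(\omega)=0$, \eqref{gain} gives
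$$(t+r)L\,\mathcal T(G)=\mathcal T(\LL_SG)+\omega^i\mathcal T(\LL_{\Omega_{0i}}G)+(A-1)\mathcal T(G).$$
All coefficients are smooth functions of $\omega$, so these identities can be iterated.
\end{proof}

\subsection{The Maxwell equations in the null frame}

The following lemma is only needed for Theorem \ref{Th2}.

\begin{Lem}\label{nulleq}
If $dG=0$ and $\nabla^\mu G_{\mu\nu}=J_\nu$, then, for $r>0$,
\begin{align*}
|\underline L\,\mathcal T(G)|&\lesssim\frac1r\sum_{|\gamma|\leq1}|\LL_{Z^\gamma}G|+|J|,\\
r^{-\frac{n-1}2}\big|L\big(r^{\frac{n-1}2}\underline\alpha\big)\big|&\lesssim\frac1r\sum_{|\gamma|\leq1}|\LL_{Z^\gamma}G|_g+|J|.
\end{align*}
\end{Lem}

\begin{proof}
We have $\partial_\mu=-\frac12L_\mu\underline L$ modulo derivatives tangent to $C_u$, and these are bounded by $r^{-1}\sum|Z\,\cdot|$. Inserting this in the two Maxwell equations bounds $i_L(\underline LG)$ and $L\wedge\underline LG$, which is the first estimate. The spherical components of the equations are
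$$\underline L(r\alpha_B)-L(r\underline\alpha_B)=-2r\slashed\nabla_B\rho,\qquad
\underline L(r^{n-2}\alpha_B)+L(r^{n-2}\underline\alpha_B)=2r^{n-2}(J_B-\slashed\nabla^C\sigma_{CB}).$$
Eliminating $\underline L\alpha$, we get $L\underline\alpha_B+\frac{n-1}{2r}\underline\alpha_B=\frac{n-3}{2r}\alpha_B+\slashed\nabla_B\rho-\slashed\nabla^C\sigma_{CB}+J_B$.
\end{proof}

\section{The modified vector fields}\label{sec4}

We use the vector fields
$$\Gamma_Z=\widehat Z\quad(Z\in\mathbb K),\qquad\Gamma_*=z_aV_a+sS,\qquad Y_a=\frac1{\tau_+}V_a\quad(1\leq a\leq n),$$
and the weights $W_Z=1$, $W_*=W$. From now on, the indices $i,j$ run over $\mathbb K\cup\{*\}$, the indices $a,b$ over $\{1,\dots,n\}$, and $p,q$ over the union of these two sets.

\subsection{An algebraic identity}

\begin{Pro}\label{key}
There are $\kappa_a^j\in\OO\big(\frac{v^0}{\tau_+^2W_j}\big)$, $\kappa'_a\in\OO(\tau_+^{-1})$ and $\zeta^b\in\OO(W^{-2})$ such that
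$$\frac1{\tau_+}H_a=\kappa_a^j\Gamma_j+\kappa'_aH_0-\frac{H_0\tau_+}{\tau_+}Y_a+z_a\zeta^bY_b.$$
\end{Pro}

\begin{proof}
For two vectors $\xi,\xi'$, consider
$$\widehat\Omega[\xi,\xi']=\eta(\xi,X)H_{\xi'}-\eta(\xi',X)H_\xi+V_{\eta(\xi,\vv)\xi'-\eta(\xi',\vv)\xi}.$$
It is a combination of the lifted rotations and boosts, with coefficients bilinear in the Cartesian components of $\xi$ and $\xi'$. Let $\kk=(t,-x)/\tau_+$. Its components are in $\OO(1)$, and
$$\eta(\kk,X)=\tau_+^{-1}-\tau_+,\qquad\eta(\kk,\vv)=-H_0\tau_+\in\OO(v^0),\qquad k_b:=\eta(\kk,\e_b)\in\OO(v^0).$$
We denote by $\OO(m)\widehat{\mathbb K}$ the combinations of the $\widehat Z$ with coefficients in $\OO(m)$. Then
\begin{equation}\label{Ka}
K_a:=\widehat\Omega[\e_a,\kk]+\tau_+^{-1}H_a=\tau_+H_a+(H_0\tau_+)V_a+z_aH_\kk
\end{equation}
belongs to $\OO(v^0)\widehat{\mathbb K}$.

It remains to rewrite $H_\kk$, which we do in three ways. First, $(v^0)^2H_\kk\in\OO((v^0)^2)\widehat{\mathbb K}$. Second, we multiply \eqref{Ka} by $z_a$ and use $z_aH_a=S-sH_0$ and $z_aV_a=\Gamma_*-sS$. This gives
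$$|z|^2H_\kk=z_aK_a-\tau_+S+\tau_+sH_0-(H_0\tau_+)(\Gamma_*-sS).$$
Third, by definition of $\widehat\Omega[\kk,\vv]$,
$$sH_\kk=\widehat\Omega[\kk,\vv]-\eta(\kk,X)H_0-k_bV_b.$$
We add the first two expressions to $t/v^0$ times the third. Since $\tau_+\lesssim v^0W$,
$$W^2H_\kk+\frac t{v^0}k_bV_b\in\OO(v^0W)\widehat{\mathbb K}+\OO(v^0)\Gamma_*+\OO(\tau_+W)H_0.$$
We insert this in \eqref{Ka}, use $z_a\in\OO(W)$ and divide by $\tau_+^2$. The result follows, with $\zeta^b=tk_b/(\tau_+v^0W^2)$.
\end{proof}

\subsection{Commutation properties}

\begin{Lem}\label{com0}
We have
\begin{align*}
[T_F,\Gamma_i]&=\lambda_i^0T_F+U_i^j\Gamma_j+P_i^aV_a,\\
[T_F,Y_a]&=-\kappa'_aT_F-\kappa_a^j\Gamma_j+B_a^bY_b,
\end{align*}
where $\lambda_i^0\in\OO(W_i)$, $U_i^j\in\OO_0^F(W_i/W_j)$, $P_i^a\in\OO_1^F(W_i)$ and $B_a^b+z_a\zeta^b\in\OO_0^F(1)$.
\end{Lem}

\begin{proof}
For the free operator, $[H_0,\widehat Z]=\iota_ZH_0$, $[H_0,V_a]=-H_a$ and
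$$[H_0,\Gamma_*]=-z_aH_a+S+sH_0=2sH_0.$$
Let $\mathsf F=T_F-H_0=F(\e_0,\e_b)V_b$. By \eqref{frame} and Lemma \ref{symb},
$$[\mathsf F,\widehat Z]\in\OO_1^F(1)V_b,\qquad[\mathsf F,V_a]\in\OO_0^F(1)V_b,\qquad[\mathsf F,\Gamma_*]\in\OO_1^F(W)V_b+\OO_0^F(W)S.$$
Replacing $H_0$ by $T_F-\mathsf F$ gives the first formula. For the second one,
$$[T_F,Y_a]\in-\frac1{\tau_+}H_a-\frac{H_0\tau_+}{\tau_+}Y_a+\OO_0^F(1)Y_b.$$
We apply Proposition \ref{key}. The two terms containing $H_0\tau_+$ cancel.
\end{proof}

\subsection{Definition of the modification}

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $]-\infty,1]$ and to $1$ on $[2,\infty[$. For a constant $R_0\geq1$ to be chosen, let
$$\chi=\chi_0(\tau_+/R_0)\,\chi_0(4t/\tau_+)\in\OO(1).$$

\begin{Def}
We set $Y_i=\Gamma_i+\Phi_i^aY_a$, where $\Phi$ vanishes at $t=0$ and solves
\begin{equation}\label{Ric}
T_F\Phi_i^b=-\chi\tau_+P_i^b+U_i^j\Phi_j^b-\Phi_i^a\big(B_a^b+\kappa_a^j\Phi_j^b\big).
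\end{equation}
\end{Def}

Note that $\Phi=0$ for $t\leq1/4$, since $\chi=0$ there. We will show that $\Phi$ exists on $\DD\times\R^n_v$. Substituting $\Gamma_j=Y_j-\Phi_j^bY_b$ in Lemma \ref{com0} and using \eqref{Ric}, we obtain the closed relations
\begin{equation}\label{com}
[T_F,Y_p]=\lambda_pT_F+M_p^qY_q,
\end{equation}
where
\begin{equation}\label{coef}
\begin{aligned}
\lambda_i&=\lambda_i^0-\Phi_i^a\kappa'_a,&\quad M_i^j&=U_i^j-\Phi_i^a\kappa_a^j,&\quad M_i^b&=(1-\chi)\tau_+P_i^b,\\
\lambda_a&=-\kappa'_a,&M_a^j&=-\kappa_a^j,&M_a^b&=B_a^b+\kappa_a^j\Phi_j^b.
\end{aligned}
\end{equation}
Let $\widetilde Y_p=Y_p+\lambda_p$. Iterating \eqref{com} gives, for $Y^\beta=Y_{\beta_1}\cdots Y_{\beta_k}$,
\begin{equation}\label{comk}
T_FY^\beta g=\widetilde Y^\beta T_Fg+\sum_{l=1}^k\widetilde Y_{\beta_1}\cdots\widetilde Y_{\beta_{l-1}}\Big(M_{\beta_l}^q\,Y_qY_{\beta_{l+1}}\cdots Y_{\beta_k}g\Big).
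\end{equation}
Finally, let $d_p$ be the divergence of $Y_p$ for the measure $dX\,dv/v^0$. As $T_F$ is divergence free, the divergence of $[T_F,Y_p]$ is $T_Fd_p$. Hence, by \eqref{com},
\begin{equation}\label{div}
T_F(d_p-\lambda_p)=M_p^q(d_q-\lambda_q)+\widetilde Y_qM_p^q.
\end{equation}

\section{Global existence}\label{sec5}

\subsection{Structure and beginning of the proof}

We use the usual local theory, based on energy estimates for
$$\|F\|_{H^k}+\sum_{|\beta|+|\gamma|\leq k}\|\psi^{-1/2}\jb v^{|\gamma|}\partial_x^\beta\partial_v^\gamma f\|_{L^2_{x,v}}$$
on the sections of the cone $\{t+r\leq R^*\}$. These norms control the current because $\psi\in L^1$, and they are finite for regular data. There is thus a unique smooth solution on $\DD$ for small $t^*$. Since $N>\frac n2+1$ and the Vlasov equation is linear in $f$, it can be continued as long as $\|F\|_{H^N}$ is bounded on these sections. It suffices to reach $t^*=R^*/10$ for every $R^*$, with uniform estimates.

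Assume $\epsilon\leq1$. At $t=0$, we express the time derivatives through the equations, by induction on their number. As $\varphi$ is bounded, \eqref{H1}--\eqref{H2} give, for $|\gamma|\leq N$ and words $D^\beta$ in $\mathbb D$ of length at most $N$,
\begin{equation}\label{init}
|F^\gamma|(0,x)\lesssim\frac{\varphi(\jb x)}{\jb x},\qquad|D^\beta f|(0,x,v)\lesssim\epsilon\,\frac{\varphi(\jb x)}{\jb x^2}\psi(v).
\end{equation}
Let $\mathcal E_N=\sum_{|\gamma|\leq N}\mathcal E[F^\gamma]$. By \eqref{energy}, \eqref{init} and \eqref{phi}, there is a constant $C_0$, depending on $\Lambda$, such that
\begin{equation}\label{energyN}
\mathcal E_N(R)\leq C_0R^{n-2}\varphi(R)^2+C_0\sum_{|\gamma|\leq N}\int_{\DD_R}|F^\gamma(\partial_t,J_\gamma)|\,dxdt.
\end{equation}
Our bootstrap assumption is
\begin{equation}\label{boot}
\forall\,R\geq1,\qquad\mathcal E_N(R)\leq4C_0R^{n-2}\varphi(R)^2.
\end{equation}
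The right hand side increases with $R$, so only $R\leq R^*$ matters, and the best constant in \eqref{boot} is continuous in $t^*$. We will improve $4C_0$ to $2C_0$ as follows.
\begin{enumerate}
\item We derive pointwise estimates on the field and control the characteristics.
\item We choose $R_0$, solve \eqref{Ric} and estimate the derivatives of $\Phi$.
\item We estimate the derivatives of Vlasov fields and of their currents.
\item We prove decay estimates for velocity averages.
\item We bound the source term in \eqref{energyN} and choose $\epsilon_0$.
\end{enumerate}
Implicit constants may depend on $C_0$ and, once it is fixed, on $R_0$, but not on $\epsilon$. We set $\ell=N-n_*$, so that $\ell\geq2$ and $2\ell\geq N$.

\subsection{Step 1: Decay estimates and characteristics}

Lemmas \ref{Sob} and \ref{tang}, together with \eqref{boot}, give
\begin{equation}\label{ptw}
|F^\gamma|\lesssim\frac{\varphi(\tau_+)}{\sqrt{\tau_+\tau_-}},\qquad|F^\gamma|_g\lesssim\frac{\varphi(\tau_+)}{\tau_+},\qquad|\gamma|\leq\ell.
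\end{equation}
For the second bound we use $Q'$ in the wave zone and the first bound elsewhere.

We fix a characteristic in $\DD$, parametrized by $t$, so that $\frac d{dt}=\frac1{v^0}T_F$. All estimates will be uniform in this choice. Let $\tau_0=\jb{x(0)}$. Along the characteristic, $t+r$ increases, $\tau_+\sim\tau_0+t$ and $du/dt=\theta^2$. The time spent in $\Sh_R$ is at most $2R$. We define
\begin{gather*}
\FF_k=\frac1{v^0}\sum_{|\gamma|\leq k}\sum_{\mu,\nu}|F^\gamma(\e_\mu,\e_\nu)|,\qquad I_k(t)=\int_0^t\FF_k\,dt',\\
\varpi=\FF_\ell+\frac{|z|+v^0}{v^0W^2}+\frac{\tau_0}{\tau_+^2}+\frac{\varphi(\tau_+)}{\tau_+},
\end{gather*}
and the nondecreasing weights
$$w_Z=1,\qquad w_*=v^0(0)+|z(0)|+\frac t{v^0(0)},\qquad w_a=\frac1{\tau_0}.$$

\begin{Lem}\label{char}
Along the characteristic,
$$\int\mathbf 1_{\Sh_R}\FF_\ell\,dt\lesssim\varphi(R),\qquad v^0\sim v^0(0),\qquad W\sim w_*,\qquad\int\varpi\,dt\lesssim1.$$
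Moreover, $\tau_+\leq4R_0\tau_0$ on the support of $1-\chi$.
\end{Lem}

\begin{proof}
By Lemma \ref{null}, \eqref{ptw} and $du=\theta^2dt$,
$$\int\mathbf 1_{\Sh_R}\FF_\ell\,dt\lesssim\varphi(R)+\frac{\varphi(R)}{\sqrt R}\int_{-2R}^{2R}\frac{du}{\sqrt{\jb u}}\lesssim\varphi(R).$$
Hence $I_\ell\lesssim1$. Since $|dv/dt|\lesssim v^0\FF_0$, we get $v^0\sim v^0(0)$.

Next, $H_0z=0$ and $z\in\OO(W)$ give $|dz/dt|\lesssim W\FF_0$. By \eqref{W} and Gr\"onwall's lemma, $W\lesssim w_*$. Applying Gr\"onwall's lemma backwards from time $t$ gives $|z(0)|\lesssim W(t)$, so $W\sim w_*$. Consequently,
$$|z(t)|+v^0(t)\lesssim w_*(0)+\int_0^tw_*\FF_0\,dt'.$$
As $\int_{t'}^\infty\frac{dt}{v^0(0)w_*^2}=\frac1{w_*(t')}$, Fubini's theorem shows that the second term of $\varpi$ has integral $\lesssim1+I_0$. The last two terms are integrable because $\tau_+\sim\tau_0+t$.

On the support of $1-\chi$, either $\tau_+\leq2R_0$ or $t\leq\tau_+/2$. In the second case, $\tau_+\leq\tau_0+\sqrt2\,t$ implies $\tau_+\leq4\tau_0$.
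\end{proof}

\subsection{Step 2: Estimates on the coefficients of the modification}

For a function $h(t,x,v)$, we consider along the characteristic
$$|h|_k=\sum_{|\beta|\leq k}\frac{|Y^\beta h|}{w^\beta},\qquad w^\beta=w_{\beta_1}\cdots w_{\beta_{|\beta|}}.$$
The weights are not differentiated. They are nondecreasing, so they can only help when we bound $\frac d{dt}|h|_k$ from above. Let
$$\Theta_k=\sum_{i,a}\frac{|\Phi_i^a|_k}{w_i},\qquad\vartheta_k=\frac{\Theta_k}{\tau_+},\qquad\NN_k=\varpi+\FF_{k+1}+\Big(\varpi+\frac1{\tau_+}\Big)\vartheta_k,$$
with $\vartheta_{-1}=0$.

\begin{Pro}\label{Phi}
If $R_0$ is large enough, independently of $\epsilon$, then $\Phi$ exists on $\DD\times\R^n_v$ and, for $0\leq k\leq N-1$,
\begin{gather}
\Theta_k(t)\lesssim\int_0^t\tau_+\FF_{k+1}\,dt',\label{Theta}\\
|\lambda_p|_k\lesssim w_p(1+\vartheta_k),\qquad|M_p^q|_k\lesssim\frac{w_p}{w_q}\,v^0\NN_k.\label{lM}
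\end{gather}
\end{Pro}

Let us first record some consequences of \eqref{Theta}. By Lemma \ref{char} and \eqref{phi},
\begin{equation}\label{low}
\vartheta_k\lesssim\varphi(\tau_+)\lesssim1\quad\text{and}\quad\NN_k\lesssim\varpi\qquad\text{if }k\leq\ell-1.
\end{equation}
Using $\int_{t'}^\infty\tau_+^{-2}dt\lesssim1/\tau_+(t')$ and Fubini's theorem, we also have, for any $k\leq N-1$,
\begin{equation}\label{high}
\vartheta_k\lesssim I_{k+1},\qquad\int_0^t\NN_k\,dt'\lesssim1+I_{k+1}.
\end{equation}

\begin{proof}
\emph{Order zero.} By \eqref{Ric} and Lemma \ref{com0},
$$\frac{d\Theta_0}{dt}\lesssim\chi\tau_+\FF_1+\varpi\Theta_0+\frac{\Theta_0^2}{\tau_+^2},$$
with a constant independent of $R_0$. As long as $\int_0^t\Theta_0\tau_+^{-2}dt'\leq1$, Gr\"onwall's lemma gives $\Theta_0\lesssim\int_0^t\chi\tau_+\FF_1\,dt'$. Fubini's theorem and Lemma \ref{char} then give
$$\int_0^t\frac{\Theta_0}{\tau_+^2}\,dt'\lesssim\int_0^t\chi\FF_1\,dt'\lesssim\sum_{R\geq R_0/2}\varphi(R).$$
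We fix $R_0$ so that the left hand side is at most $\frac12$. By continuity, $\Phi$ exists on every characteristic and \eqref{Theta} holds for $k=0$.

\emph{Derivatives of the coefficients.} Let $1\leq k\leq N-1$ and assume \eqref{Theta} at the orders less than $k$. Call an integer \emph{low} if it is less than $\min(k,\ell)$. Then \eqref{low} is known at low orders. Since $2\min(k,\ell)>k$, when at most $k$ derivatives are distributed among the factors of a product, all the factors but one receive a low number of them. We use this in every product below.

If $c\in\OO(m)$, then $Y_ic=\Gamma_ic+\Phi_i^aY_ac$, where $\Gamma_ic\in\OO(mW_i)$ and $Y_ac\in\OO(m/\tau_+)$. Recall that $W_i\sim w_i$ and $1/\tau_+\lesssim w_a$. By iteration, $Y^\beta c/w^\beta$ is a sum of terms bounded by $m\,\vartheta_{l_1}\cdots\vartheta_{l_h}$, with $h\geq0$ and $\sum_{\nu=1}^h(l_\nu+1)\leq|\beta|$. If $c\in\OO_1^F(m)$, there is one more factor $v^0\FF_{l_0+1}$, with $l_0+\sum_{\nu=1}^h(l_\nu+1)\leq|\beta|$. Thus, for $l\leq k$,
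\begin{equation}\label{tame}
\begin{aligned}
|c|_l&\lesssim m(1+\vartheta_{l-1})&&\text{if }c\in\OO(m),\\
|c|_l&\lesssim mv^0(\FF_{l+1}+\varpi\vartheta_{l-1})&&\text{if }c\in\OO_1^F(m).
\end{aligned}
\end{equation}
For $z$ we need a better bound. We have
$$\widehat Zz_a\in\OO(1)z_b+\OO(v^0),\qquad\Gamma_*z_a\in\OO(W)z_b,\qquad Y_bz_a\in\OO(W/\tau_+).$$
An induction on $l$ using \eqref{tame} then yields
$$|z_a|_l\lesssim|z|+v^0+W\Big(\frac{\tau_0}{\tau_+}+\vartheta_{l-1}\Big).$$
As $\zeta^b\in\OO(W^{-2})$ and $v^0W\gtrsim\tau_+$, it follows that $|B_a^b|_l\lesssim v^0\NN_l$. The other terms in \eqref{coef} are bounded by \eqref{tame}:
\begin{gather*}
\frac{w_j}{w_i}|U_i^j|_l\lesssim v^0(\FF_{l+1}+\varpi\vartheta_{l-1}),\qquad
\frac{w_j}{w_a}|\kappa_a^j|_l\lesssim v^0\frac{\tau_0}{\tau_+^2}(1+\vartheta_{l-1}),\\
\frac{w_j}{w_i}|\Phi_i^a\kappa_a^j|_l+|\kappa_a^j\Phi_j^b|_l\lesssim v^0\frac{\vartheta_l}{\tau_+},\qquad
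\frac{w_b}{w_i}|(1-\chi)\tau_+P_i^b|_l\lesssim v^0(\FF_{l+1}+\varpi\vartheta_{l-1}).
\end{gather*}
In the last one we used that $\tau_+w_b\lesssim1$ on the support of $1-\chi$. The $\lambda_p$ are handled in the same way. This proves \eqref{lM} at all orders $l\leq k$.

\emph{Derivatives of $\Phi$.} We apply \eqref{comk} to \eqref{Ric}. Then $d\Theta_k/dt$ is bounded by a sum of products of factors $1+\vartheta_l$, coming from $\lambda$, with exactly one of
$$\tau_+\FF_{l_1+1},\qquad\varpi\Theta_{l_1-1},\qquad\NN_{l_1}\Theta_{l_2}.$$
In each product the orders add up to at most $k$, so at most one of them is not low. If it is $l_1$ in the last expression, we use $\Theta_{l_2}\lesssim\tau_+\varphi(\tau_+)$ and $\varphi(\tau_+)/\tau_+\leq\varpi$. If it belongs to a factor $1+\vartheta_l$, the rest of the product is $\lesssim\tau_+\varpi$, and $\tau_+\vartheta_l\leq\Theta_k$. The other cases are immediate. We obtain
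$$\frac{d\Theta_k}{dt}\lesssim\tau_+\FF_{k+1}+\varpi\Theta_k.$$
Since $\Phi=0$ near $t=0$, Gr\"onwall's lemma gives \eqref{Theta}.
\end{proof}

\subsection{Step 3: Estimates on the Vlasov field and on its current}

\begin{Pro}\label{Vlasov}
If $T_Fg=0$ and $k\leq N$, then $|g|_k(t)\lesssim(1+I_k(t))|g|_k(0)$. If $k\leq N-2$, then $|d_p|_k\lesssim w_p(1+I_{k+2})$.
\end{Pro}

\begin{proof}
In \eqref{comk}, the factors $\lambda$ and $M$ receive at most $k-1$ derivatives in total. If $k\leq\ell$, \eqref{lM} and \eqref{low} give $\frac d{dt}|g|_k\lesssim\varpi|g|_k$. If $k>\ell$, at most one of these factors receives $\ell$ derivatives or more, and then $g$ receives at most $N-\ell\leq\ell$. Hence
$$\frac d{dt}|g|_k\lesssim\varpi|g|_k+\NN_{k-1}|g|_\ell.$$
We conclude by Gr\"onwall's lemma and \eqref{high}.

Let $\Delta_k=\sum_p|d_p-\lambda_p|_k/w_p$. Near $t=0$ we have $\Phi=0$, so that $d_i-\lambda_i\in\OO(W_i)$ and $d_a-\lambda_a\in\OO(1/\tau_+)$. Thus $\Delta_k(0)\lesssim1$. We apply \eqref{comk} to \eqref{div}. If $k\leq\ell-2$, we get $d\Delta_k/dt\lesssim\varpi(1+\Delta_k)$, so $\Delta_k\lesssim1$. For larger $k$, when a factor $\lambda$ or $M$ receives at least $\ell$ derivatives, $d-\lambda$ receives at most $N-2-\ell\leq\ell-2$. Hence $d\Delta_k/dt\lesssim\varpi\Delta_k+\NN_{k+1}$, and we conclude in the same way.
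\end{proof}

In the next statement, $|g|_k(0)$, $\tau_0$ and the time integrals refer to the characteristic through $(t,x,v)$.

\begin{Pro}\label{current}
Let $T_Fg=0$, where $g$ is either $f$ or one of the majorants of Step 4. For $|\gamma|\leq N$ in the first case, and $|\gamma|\leq1$ in the second, we can write
$$\LL_{Z^\gamma}J(g)=\int h_\gamma^\mu\,\e_\mu\frac{dv}{v^0}.$$
If $|\gamma|\leq\ell-1$, one can take $|h_\gamma|\lesssim|g|_{|\gamma|}(0)$. For $g=f$ and any $|\gamma|\leq N$, one can take
\begin{equation}\label{top}
|h_\gamma|\lesssim|f|_N(0)\left[(1+I_N)\Big(1+\frac{\tau_+\varphi(\tau_+)}{\tau_0}\Big)+\frac1{\tau_0}\int_0^t\tau_+\FF_N\,dt'\right].
\end{equation}
\end{Pro}

\begin{proof}
The field $Y_Z-Z$ only contains $v$-derivatives. Its divergence for $dv/v^0$ is $d_Z-(n+1)\iota_Z$. Integrating by parts in $v$ and using \eqref{frame}, we get
\begin{equation}\label{ipp}
\LL_Z\int h^\mu\e_\mu\frac{dv}{v^0}=\int\big(Y_Zh^\mu+c^\mu_\nu h^\nu\big)\e_\mu\frac{dv}{v^0},\qquad c_\nu^\mu\in d_Z\delta_\nu^\mu+\OO(1)+\Phi_Z^a\,\OO(\tau_+^{-1}).
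\end{equation}
By the previous two propositions, $|c|_k\lesssim1+I_{k+2}$. To justify \eqref{ipp}, note that $\FF_N$ is bounded on the compact set $\DD$, uniformly in $v$. By Lemma \ref{char} and the bounds above, all the integrands are then dominated by integrable functions of $v$. Cutoffs $\chi_0(v^0/\lambda)$ have bounded $Y_Z$ derivatives, so there is no boundary term.

Applying \eqref{ipp} $|\gamma|$ times to $h^\mu=\delta_0^\mu g$ proves the first bound, because $c$ receives at most $\ell-2$ derivatives.

For \eqref{top}, we treat the innermost vector field $Z$ with \eqref{lift}, that is,
$$\LL_ZJ(f)=J\big(Y_Zf-\Phi_Z^aY_af\big).$$
We then apply \eqref{ipp} at most $N-1$ times. Each term of $h_\gamma$ is a product of factors $Y^{\beta'}c$ with either $Y^\beta Y_Zf$ or $(Y^{\beta''}\Phi_Z^a)\,Y^\beta Y_af$. All these words only contain fields of weight $1$, and
$$|\beta|+|\beta''|+\sum(|\beta'|+1)\leq N-1<2\ell.$$
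So at most one of the numbers $|\beta|$, $|\beta''|$, $|\beta'|+1$ is $\geq\ell$. When they are less than $\ell$,
\begin{gather*}
|Y^{\beta'}c|\lesssim1,\qquad|Y^{\beta''}\Phi_Z^a|\lesssim\tau_+\varphi(\tau_+),\qquad
|Y^\beta Y_Zf|+\tau_0|Y^\beta Y_af|\lesssim|f|_N(0).
\end{gather*}
For the exceptional factor, the first and third bounds hold with an extra factor $1+I_N$, and the second one is replaced by \eqref{Theta}.
\end{proof}

\subsection{Step 4: Decay estimates for velocity averages}

We call \emph{majorant} a solution of $T_Fg=0$ with smooth data $g_1(x)g_2(v)>0$ such that $\jb x|\nabla g_1|\lesssim g_1$, $\jb v|\nabla g_2|\lesssim g_2$ and $g_2\in L^1$. We set $\mm(R)=\int_{|x|\leq R}g_1\,dx$. Note that $\mm(2R)\lesssim\mm(R)$ for $R\geq1$.

\begin{Pro}\label{disp}
A majorant satisfies, in $\DD$,
\begin{gather}
\int g\,dv\lesssim\frac{\mm(\tau_+)}{\tau_+^{n-1}\tau_-},\qquad\int\theta^2g\,dv\lesssim\frac{\mm(\tau_+)}{\tau_+^n},\label{disp1}\\
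\int_\R\Big(\sup_{C_u\cap\Sh_R\cap\DD}\int g\,dv\Big)du\lesssim\frac{\mm(R)}{R^{n-1}}.\label{disp2}
\end{gather}
\end{Pro}

\begin{proof}
We have $|g|_1(0)\lesssim g(0)$, and $g$ is constant along characteristics. Proposition \ref{current} thus applies with $|h_\gamma|\lesssim g$ for $|\gamma|=1$. Let
$$j^0=\int g\,dv,\qquad j^L=\int\theta^2g\,dv=-\eta(J(g),L).$$
Since $|\e_\mu|\lesssim v^0$, we get $|Zj^0|\lesssim j^0$ for $Z\in\mathbb K$. Since $|\eta(L,\e_\mu)|\leq v^0\theta^2$, Lemma \ref{tang} gives $|Z'j^L|\lesssim j^L$ for $Z'\in\mathbb K'$. By Lemma \ref{Sob}, $j^0$ is almost constant on $Q$ and on $Q'$, and $j^L$ is almost constant on $Q'$.

The particles crossing $Q$ or $Q'$ start in $\{|x|\lesssim\tau_+\}$ and cross these sets only once. Conservation of mass gives
$$\int_Qj^0\,dx+\int_{Q'}j^L\,dx\lesssim\mm(\tau_+).$$
This proves the first estimate of \eqref{disp1}, and the second one in the wave zone. Outside the wave zone, the first estimate implies the second one and also bounds the corresponding part of \eqref{disp2}. At a point of $C_u\cap\Sh_R$ in the wave zone, $j^0$ is bounded by its average on the sphere $C_u\cap\Sigma_{R/4}\subset Q'$, whose radius is $\sim R$. Integrating in $u$ and using conservation of mass on $\Sigma_{R/4}$ gives \eqref{disp2}.
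\end{proof}

\subsection{Step 5: Improvement of the energy estimate}

Let
$$\mathcal G=\sum_{|\gamma|\leq N}\big(|F^\gamma|_g+\theta|F^\gamma|\big),$$
so that $\FF_N\lesssim\mathcal G$ by Lemma \ref{null}. To each characteristic we associate the numbers
$$\mathcal A_R=\int\mathbf 1_{\Sh_R\cap\DD}\,\mathcal G\,dt,\qquad
\mathcal B_R=\mathbf 1_{|x(0)|\leq2R}\bigg(1+\sum_{R'\leq R}\Big(1+\frac{R'}{R\varphi(R)}\Big)\mathcal A_{R'}\bigg).$$
We view them as functions of its initial point.

\begin{Lem}\label{AB}
For any majorant $g$, with $\|\cdot\|_g$ the norm of $L^2(g(0,x,v)\,dxdv)$,
$$\|\mathcal A_R\|_g\lesssim\varphi(R)\,\mm(R)^{\frac12},\qquad\|\mathcal B_R\|_g\lesssim\mm(R)^{\frac12}.$$
\end{Lem}

\begin{proof}
By the Cauchy-Schwarz inequality in $t$, and since the flow preserves $g\,dxdv$,
$$\|\mathcal A_R\|_g^2\lesssim R\sum_{|\gamma|\leq N}\int_{\Sh_R\cap\DD}\Big(|F^\gamma|_g^2\int g\,dv+|F^\gamma|^2\int\theta^2g\,dv\Big)dxdt.$$
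For the first term we foliate by the cones $C_u$ and use \eqref{disp2}. For the second one we foliate by the slices $\Sigma_t$ and use \eqref{disp1}. With \eqref{boot}, we obtain
$$\|\mathcal A_R\|_g^2\lesssim R\,\mathcal E_N(2R)\,\frac{\mm(R)}{R^{n-1}}\lesssim\varphi(R)^2\mm(R).$$
The bound on $\mathcal B_R$ follows from this and \eqref{phi}.
\end{proof}

Let $g$ and $g'$ be the majorants with data
$$\frac{\varphi(\jb x)}{\jb x^2}\psi(v)\qquad\text{and}\qquad\frac{\varphi(\jb x)}{\jb x^3}\psi(v),$$
so that $g'=g/\tau_0$. Their masses satisfy
\begin{equation}\label{mass}
\mm(R)\lesssim R^{n-2}\varphi(R),\qquad\mm'(R)\lesssim R^{n-3}.
\end{equation}
When $n=3$, the second bound is exactly the Dini condition.

As $\Phi=0$ near $t=0$, \eqref{init} gives $|f|_N(0)\lesssim\epsilon g$. Hence, by \eqref{top}, we have in $\Sh_R\cap\DD$
$$|h_{\gamma'}|\lesssim\epsilon\,\mathcal B_R\big(g+R\varphi(R)g'\big),\qquad|\gamma'|\leq N.$$
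We now use the last estimate of Lemma \ref{null}, integrate along the characteristics, and apply Lemma \ref{AB} and \eqref{mass}. For $|\gamma|\leq N$,
\begin{align*}
\int_{\Sh_R\cap\DD}|F^\gamma(\partial_t,J_\gamma)|\,dxdt
&\lesssim\sum_{|\gamma'|\leq N}\int_{\Sh_R\cap\DD}\int\mathcal G\,|h_{\gamma'}|\,dv\,dxdt\\
&\lesssim\epsilon\Big(\|\mathcal A_R\|_g\|\mathcal B_R\|_g+R\varphi(R)\|\mathcal A_R\|_{g'}\|\mathcal B_R\|_{g'}\Big)\\
&\lesssim\epsilon\,R^{n-2}\varphi(R)^2.
\end{align*}
We sum over the shells which meet $\DD_R$, using \eqref{phi}. Then \eqref{energyN} gives
$$\mathcal E_N(R)\leq(C_0+C\epsilon)R^{n-2}\varphi(R)^2,$$
where $C$ does not depend on $\epsilon$, $t^*$ or $R^*$. This improves \eqref{boot} if $\epsilon\leq\epsilon_0:=\min(1,C_0/C)$.

The solution is therefore global, and all the estimates of this section hold on $\R_+\times\R^n$. The first two items of Theorem \ref{Th1} are \eqref{boot} and \eqref{ptw}. The third one follows from the first bound of Proposition \ref{current}, \eqref{disp1} and \eqref{mass}. The last one follows from Lemma \ref{char}, since $|dv/dt|\lesssim v^0\FF_0$ is integrable. \qed

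\section{Sharp decay estimates}\label{sec6}

We prove Theorem \ref{Th2}. Constants may now depend on the additional norms of the data.

\subsection{The velocity averages}

Let $g$ and $\widetilde g$ be the majorants with data $\jb x^{-\sbb}\jb v^{-\scc}$ and $\jb x^{-\sbb}\jb v^{2-\scc}$. Both have $\mm(R)\lesssim R^{n-\bar\sbb}$. As in \eqref{init}, $|f|_N(0)\lesssim g$. Since $1\leq2\theta^2(v^0)^2$ and $v^0\sim v^0(0)$, we have $g\lesssim\theta^2\widetilde g$. Thus, by \eqref{disp1},
\begin{equation}\label{sharpg}
\int g\,dv\lesssim\tau_+^{-\bar\sbb}.
\end{equation}
The first assertion follows from Proposition \ref{current}.

\subsection{The electromagnetic field}

For $|\gamma|\leq\ell-1$, we now have $|J_\gamma|\lesssim\tau_+^{-\sa-1}$ and $|F^\gamma|(0,x)\lesssim\jb x^{-\sa}$.

\begin{Lem}\label{rough}
For $|\gamma|\leq\ell-n_*-1$, we have $|F^\gamma|\lesssim(\tau_+/\tau_-)^{\frac12}\RR_{\frac n2}$.
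\end{Lem}

\begin{proof}
Let $|\gamma|\leq\ell-1$ and let $G$ be $F^\gamma$ extended by $0$ to $t<0$. In the sense of distributions,
$$\Box G_{\mu\nu}=\partial_\mu\nabla^\lambda G_{\lambda\nu}-\partial_\nu\nabla^\lambda G_{\lambda\mu}+\partial^\lambda(dG)_{\lambda\mu\nu}.$$
Let $\mathsf E$ be the forward fundamental solution of $\Box$. Each component of $G$ is then a linear combination of terms $\partial_\lambda\mathsf E*h$, where either $h=\mathbf 1_{t>0}h_1$ with $|h_1|\lesssim\tau_+^{-\sa-1}$, or $h=\delta_{t=0}h_2$ with $|h_2|\lesssim\jb x^{-\sa}$.

We split $h=\sum_Rh_R$, with $h_R=\mathbf 1_{\Sh_R}h$, and we estimate each piece on the set $Q$ associated to $(t,x)$. The pieces with $R\gg\tau_+$ do not contribute. By Plancherel's theorem, $\|\partial\mathsf E*h_R\|_{L^2(\Sigma_t)}\lesssim R^{\frac n2-\sa}$.

Suppose now that $R\leq c\tau_-$, with $c$ a small constant. Recall that $\mathsf E$ vanishes outside the light cone and that, strictly inside it, $\mathsf E$ is a constant multiple (possibly zero) of $(t^2-r^2)^{-\frac{n-1}2}$. As $h_R$ has total mass $\lesssim R^{n-\sa}$, we have on $Q$
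$$|\partial\mathsf E*h_R|\lesssim(\tau_+\tau_-)^{-\frac{n-1}2}\tau_-^{-1}R^{n-\sa}.$$
Since $\sa<n$, the sum of these pieces is $\lesssim\tau_-^{\frac n2-\sa}$ in $L^2(Q)$. Altogether,
$$\|F^\gamma\|_{L^2(Q)}\lesssim\int_{\tau_-}^{2\tau_+}\lambda^{\frac n2-\sa-1}d\lambda,$$
and we conclude by Lemma \ref{Sob}.
\end{proof}

Outside the wave zone, the lemma gives $|F^\gamma|\lesssim\tau_+^{-\sa}$, which is the required estimate. In the wave zone it gives
$$|F^\gamma|\lesssim\tau_+^{-\frac{n-1}2}\tau_-^{\frac{n-1}2-\sa}\quad\text{if }\sa>\tfrac n2,\qquad|F^\gamma|\lesssim\tau_+^{-\sa}(\tau_+/\tau_-)^{\frac34}\quad\text{if }\sa\leq\tfrac n2.$$
We integrate the first estimate of Lemma \ref{nulleq} along the integral curve of $\underline L$, starting from the boundary of the wave zone on the same side of $C_0$. In both cases we obtain $|F^\gamma|_g\lesssim\RR_{\frac{n+1}2}$ for $|\gamma|\leq\ell-n_*-2$.

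If $\sa>\frac n2$, the bound on $|F^\gamma|$ is already $\RR_{\frac{n-1}2}$. If $\sa\leq\frac n2$, we have just proved that $|F^\gamma|_g\lesssim\tau_+^{-\sa}$. We then integrate the second estimate of Lemma \ref{nulleq} along the integral curve of $L$, starting from $r=2\tau_-$, where $\tau_+\sim\tau_-$. For $|\gamma|\leq\ell-n_*-3$,
$$r^{\frac{n-1}2}|\underline\alpha(F^\gamma)|\lesssim\tau_-^{\frac{n-1}2-\sa}+\int_{2\tau_-}^r\lambda^{\frac{n-1}2-\sa-1}d\lambda.$$
This proves the second assertion.

\subsection{The unmodified vector fields and scattering}

Let $\sa>2$ and $k=N-2n_*-3$. We may decrease $\sa$ so that $2<\sa<\frac52$. As $n\geq4$, the second assertion and Lemma \ref{null} give
$$\tau_+\FF_k\lesssim\tau_+^{1-\sa}+\theta^2\tau_-^{1-\sa}.$$
Since $du=\theta^2dt$, the integral of the right hand side is uniformly bounded along the characteristics, and also along the free trajectories. By \eqref{Theta}, $\Theta_{k-1}\lesssim1$ if $k\geq1$. We write $\widehat Z=Y_Z-\Phi_Z^aY_a$ and use $w_a\leq1$. For $|\gamma|\leq k$, this gives $|\widehat Z^\gamma f|\lesssim|f|_k\lesssim g$, and we apply \eqref{sharpg}.

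Finally, $|V_af|=\tau_+|Y_af|\lesssim\tau_+$, so
$$\Big|\frac d{dt}f(t,x+t\widehat v,v)\Big|\lesssim\tau_+\FF_0,$$
which is integrable along the free trajectory. \qed

\section{Counterexamples}\label{sec7}

\subsection{The Dini condition is necessary}

The first part of Theorem \ref{Th3} follows from the next proposition.

\begin{Pro}
Let $\varphi$ be as in the first part of Theorem \ref{Th3}, and let $g_2\geq0$ be a radial function of $C_c^\infty(\R^n)$ equal to $1$ on the unit ball. Consider one species of unit mass and charge, with
$$f_0=\epsilon\,\varphi(\jb x)\jb x^{-2}g_2(v),\qquad E_0(x)=x\int_0^1\!\!\int f_0(\lambda x,v)\,dv\,\lambda^{n-1}d\lambda,\qquad(F_0)_{ij}=0.$$
These data satisfy \eqref{H1}--\eqref{H2} with constants $O(\epsilon)$. If $\epsilon$ is small and the solution is global, then $|v(t)|\to\infty$ along every characteristic starting with $x\neq0$ and $\omega\cdot\widehat v\geq\frac12$.
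\end{Pro}

\begin{proof}
The bounds on the data follow from $\varphi(\jb{\lambda x})\leq\lambda^{-1/4}\varphi(\jb x)$ for $0<\lambda\leq1$ and from $n\geq3$. By uniqueness, the solution is spherically symmetric. Hence $F_{ij}=0$ and
$$E=\frac{\mathsf Q(t,r)}{|\mathbb S^{n-1}|\,r^{n-1}}\,\omega,\qquad\mathsf Q(t,r)=\int_{|x|\leq r}\int f\,dvdx.$$
We have $0\leq\mathsf Q(t,r)\leq\mathsf Q(0,r+t)\lesssim\epsilon(r+t)^{n-2}$. Along a characteristic, $x\wedge v$ is constant and $\frac d{dt}(\omega\cdot v)\geq|E|$. Thus, once $dr/dt$ is nonnegative, it is nondecreasing. In particular, the characteristics of the statement satisfy $t/2\leq r(t)\leq r(0)+t$.

For large $t$, consider the particles starting with
$$t/200\leq|x|\leq t/100,\qquad x\cdot v\geq0,\qquad|v|\leq1/100.$$
Up to time $t$ they stay in $\{t/200\leq r\leq2t\}$, where $|E|\lesssim\epsilon/t$. If $\epsilon$ is small, their momenta stay below $1/10$, so they are in $\{r\leq t/2\}$ at time $t$. Their total charge is $\gtrsim\epsilon t^{n-2}\varphi(t)$. Along the characteristics of the statement, we deduce that $\frac d{dt}(\omega\cdot v)\gtrsim\epsilon\varphi(t)/t$ for large $t$. This is not integrable.
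\end{proof}

\subsection{Stationary solutions in dimensions $n\geq5$}

The spatial trace of the Maxwell stress tensor is $\frac{n-2}2|E|^2-\frac{n-4}2\sum_{i<j}F_{ij}^2$. For $n\geq5$ its magnetic part is negative, so the virial identity no longer rules out self-confinement. We prove the second part of Theorem \ref{Th3} by a variational argument. It is modelled on the construction of steady vortex rings by Fraenkel-Berger \cite{FB} and uses, as in Ni \cite{Ni}, an equation in two more dimensions. The notations of this subsection are independent of the previous ones.

\subsubsection{Reduction to an elliptic equation}

Write $n=2m+j$ with $j\in\{0,1\}$, $x=(x',x'')\in\R^{2m}\times\R^j$ and $\varrho=|x'|$. Let
$$\Xi=\sum_{l=1}^m\big(x^{2l-1}\partial_{2l}-x^{2l}\partial_{2l-1}\big),\qquad F=-d(g\,\Xi),\qquad g=g(\varrho,x'').$$
We also regard $g$ as a function on $\R^{n+2}=\R^{2m+2}\times\R^j$, radial in the first variable. Then $g\Xi$ is divergence free and
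$$\nabla^iF_{il}=-\Delta(g\Xi)_l=-(\Delta_{n+2}\,g)\,\Xi_l.$$
For a particle of charge $\pm1$, the quantities $v^0$ and $\varrho^2g\pm\Xi\cdot v$ are conserved.

Fix a smooth convex function $h$, with $0\leq h'\leq1$, which vanishes exactly on $]-\infty,2]$. For $R\geq1$, let $\mathcal U=\{\varrho<R,\ |x''|<R\}$. Choose a smooth nonincreasing function $\mathsf H\geq0$ such that $\mathsf H(v^0)$ is supported in $\{|v|\leq1/R\}$ and has integral $1$ in $v$. We set
$$P(\varrho,a)=\int\mathsf H(v^0)\,h(a+\varrho v^1)\,dv,\qquad
f_\pm=-\frac1{2\lambda}\mathbf 1_{\mathcal U}\,\mathsf H'(v^0)\,h(\varrho^2g\pm\Xi\cdot v),\quad\lambda>0.$$
Since $f_-(x,v)=f_+(x,-v)$, the charge density vanishes. By an integration by parts in $v$, the current is $\lambda^{-1}\mathbf 1_{\mathcal U}\,\partial_aP(\varrho,\varrho^2g)\,\Xi$. We therefore look for $g\neq0$ such that
\begin{equation}\label{GS}
-\lambda\,\Delta_{n+2}\,g=\mathbf 1_{\mathcal U}\,\partial_aP(\varrho,\varrho^2g),
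\end{equation}
with $\varrho^2g\leq1$ near $\partial\mathcal U$. This last condition makes $f_\pm$ and the right hand side of \eqref{GS} vanish near $\partial\mathcal U$. For $\varrho\leq R$, the function $P(\varrho,\cdot)$ is convex and vanishes for $a\leq1$, so
\begin{equation}\label{Pprop}
0\leq\partial_aP\leq1,\qquad h(a)\leq P\leq a\,\partial_aP.
\end{equation}

\subsubsection{The variational problem}

We maximize
$$\mathcal P(g)=\int_{\mathcal U}\varrho^{-2}P(\varrho,\varrho^2g)$$
over the functions $g\in\dot H^1(\R^{n+2})$ which are radial in the first variable and satisfy $\|\nabla g\|_{L^2}\leq1$. By \eqref{Pprop}, $\mathcal P$ is Lipschitz on $L^1(\mathcal U)$, so a maximizer exists by Rellich's theorem. Replacing $g$ by $|g|$ and using Steiner symmetrization, we may assume that $g\geq0$ and that $g$ is even and nonincreasing in $|x''|$.

The rescaling $g\mapsto\delta^{-2}g(\cdot/\delta)$ preserves $\sup\varrho^2g$ and multiplies $\|\nabla g\|_{L^2}^2$ by $\delta^{n-4}$. As $n\geq5$, there is a competitor, supported in the unit ball, with $\sup\varrho^2g>2$. By \eqref{Pprop}, the maximum is at least a constant $c_0>0$ independent of $R$. For the maximizer, \eqref{Pprop} also gives $\mathcal P'(g)g\geq\mathcal P(g)\geq c_0$. Hence $\|\nabla g\|_{L^2}=1$, and \eqref{GS} holds with $\lambda=\mathcal P'(g)g\geq c_0$.

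In particular, $0\leq-\Delta_{n+2}\,g\leq1/c_0$. So $g$ is continuous and, for any ball $B(y,d)\subset\R^{n+2}$,
\begin{equation}\label{mean}
g(y)\leq\frac1{|B(y,d)|}\int_{B(y,d)}g+C_1d^2,
\end{equation}
where $C_1$ does not depend on $R$.

\subsubsection{Confinement}

\begin{Lem}
There is $R_1\geq1$, independent of $R$, such that $\varrho^2g\leq1$ if $\varrho\geq R_1$ or $|x''|\geq R_1$.
\end{Lem}

\begin{proof}
If $j=0$, then $g$ is radial and $g(\varrho)\leq\int_\varrho^\infty|g'|\lesssim\varrho^{-n/2}$, which suffices as $n\geq6$.

Let $j=1$. In the variables $(\varrho,x'')$, the Lebesgue measure of $\R^{n+2}$ is a multiple of $\varrho^nd\varrho\,dx''$. Fix a point $y$ with $\varrho$ large, and let $\mathsf D$ be the planar disc of radius $\varrho/2$ centered at $(\varrho,x'')$. By Hardy's inequality,
$$\int_{\mathsf D}\big(|\nabla g|^2+\varrho^{-2}g^2\big)\,d\varrho\,dx''\lesssim\varrho^{-n}.$$
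The Sobolev inequality in the plane then gives $\big(\varrho^{-2}\int_{\mathsf D}g^{16}\big)^{1/16}\lesssim\varrho^{-n/2}$. Choose $d$ with $C_1d^2\varrho^2=\frac12$. The average of $g$ on $B(y,d)$ is bounded by a constant times its average on the planar disc of radius $d$. By H\"older's inequality, the latter is $\lesssim(\varrho/d)^{1/8}\varrho^{-n/2}$. So \eqref{mean} yields
$$\varrho^2g(y)\leq\tfrac12+C\varrho^{\frac94-\frac n2}.$$
Since $n\geq5$, this is at most $1$ for $\varrho\geq R_2$, with $R_2$ independent of $R$.

It remains to consider $\varrho\leq R_2$ and $|x''|$ large. We fix $d\leq1$ with $C_1d^2R_2^2\leq\frac12$. By the Sobolev inequality, $g$ is bounded in $L^{2+4/n}(\R^{n+2})$. As $g$ is nonincreasing in $|x''|$, we get $\int_{B(y,d)}g^{2+4/n}\lesssim1/|x''|$, and we conclude again by \eqref{mean}.
\end{proof}

We take $R=2R_1$. The right hand side of \eqref{GS} is then smooth wherever $g$ is, so $g$ is smooth by elliptic regularity. The functions $f_\pm$ are smooth, nonnegative and compactly supported. They solve the stationary Vlasov equations, being functions of conserved quantities in $\mathcal U$ and vanishing near $\partial\mathcal U$. They are not zero, because $g\neq0$. Finally, $g$ is the Newtonian potential in $\R^{n+2}$ of a smooth compactly supported function. Hence $|\partial^\beta g|\lesssim\jb x^{-n-|\beta|}$ and $|\partial^\beta F|\lesssim\jb x^{-n-|\beta|}$. This completes the proof of Theorem \ref{Th3}. \qed

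\begin{thebibliography}{99}

\bibitem{BGS} Yu.~O. Belyaeva, B.~Gebhard and A.~L. Skubachevskii.
A general way to confined stationary Vlasov-Poisson plasma configurations. arXiv:2008.01467.

\bibitem{B4} L.~Bigorgne.
Asymptotic properties of small data solutions of the Vlasov-Maxwell system in high dimensions. {\em M\'em. Soc. Math. Fr.}, 2022. The numbering used here is that of arXiv:1712.09698.

\bibitem{B3} L.~Bigorgne.
Sharp asymptotic behavior of solutions of the 3d Vlasov-Maxwell system with small data. {\em Comm. Math. Phys.}, 2020. arXiv:1812.11897.

\bibitem{Bscat} L.~Bigorgne.
Global existence and modified scattering for the solutions to the Vlasov-Maxwell system with a small distribution function. {\em Anal. PDE}, 18(3):629--714, 2025.

\bibitem{Bwave} L.~Bigorgne.
Global dynamics of Vlasov-wave systems without the null condition under exponential momentum decay. arXiv:2608.27053.

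\bibitem{CK} D.~Christodoulou and S.~Klainerman.
Asymptotic properties of linear field equations in Minkowski space. {\em Comm. Pure Appl. Math.}, 43(2):137--199, 1990.

\bibitem{FJS} D.~Fajman, J.~Joudioux and J.~Smulevici.
A vector field method for relativistic transport equations with applications. {\em Anal. PDE}, 10(7):1539--1612, 2017.

\bibitem{FJS2} D.~Fajman, J.~Joudioux and J.~Smulevici.
Sharp asymptotics for small data solutions of the Vlasov-Nordstr\"om system in three dimensions. arXiv:1704.05353.

\bibitem{FB} L.~E. Fraenkel and M.~S. Berger.
A global theory of steady vortex rings in an ideal fluid. {\em Acta Math.}, 132:13--51, 1974.

\bibitem{GS1} R.~T. Glassey and W.~A. Strauss.
Singularity formation in a collisionless plasma could occur only at high velocities. {\em Arch. Rational Mech. Anal.}, 92(1):59--90, 1986.

\bibitem{GS2} R.~T. Glassey and W.~A. Strauss.
Absence of shocks in an initially dilute collisionless plasma. {\em Comm. Math. Phys.}, 113(2):191--208, 1987.

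\bibitem{Kl} S.~Klainerman.
Uniform decay estimates and the Lorentz invariance of the classical wave equation. {\em Comm. Pure Appl. Math.}, 38(3):321--332, 1985.

\bibitem{MPB} G.~Mattingly, S.~Pankavich and J.~Ben-Artzi.
Sharp time decay and scattering of small data solutions to the relativistic Vlasov-Maxwell system. arXiv:2609.29013.

\bibitem{Ni} W.-M. Ni.
On the existence of global vortex rings. {\em J. Analyse Math.}, 37:208--247, 1980.

\bibitem{OAI} OpenAI.
Global classical solutions of the three-dimensional relativistic Vlasov-Maxwell system. Preprint, github.com/openai/math, September 2026.

\bibitem{Ort} M.~Ortaggio.
Asymptotic behaviour of Maxwell fields in higher dimensions. arXiv:1406.3186.

\bibitem{PB} S.~Pankavich and J.~Ben-Artzi.
Modified scattering of solutions to the relativistic Vlasov-Maxwell system inside the light cone. arXiv:2306.11725.

\bibitem{Sc} J.~Schaeffer.
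A small data theorem for collisionless plasma that includes high velocity particles. {\em Indiana Univ. Math. J.}, 53(1):1--34, 2004.

\bibitem{Sm} J.~Smulevici.
Small data solutions of the Vlasov-Poisson system and the vector field method. {\em Ann. PDE}, 2(2):Art. 11, 2016.

\bibitem{Sogge} C.~D. Sogge.
{\em Lectures on nonlinear wave equations}. International Press, Boston, 1995.

\bibitem{Wang} X.~Wang.
Propagation of regularity and long time behavior of the 3D massive relativistic transport equation II: Vlasov-Maxwell system. arXiv:1804.06566.

\bibitem{Weber} J.~Weber.
Confined steady states of a relativistic Vlasov-Maxwell plasma in a long cylinder. arXiv:2002.02323.

\bibitem{WY} D.~Wei and S.~Yang.
On the 3D relativistic Vlasov-Maxwell system with large Maxwell field. arXiv:2005.06130.

\end{thebibliography}

\end{document}
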